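# The generic real-analytic diffeomorphism has trivial centralizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Smale's centralizer problem in the real-analytic category: on every closed connected analytic manifold, the generic analytic diffeomorphism commutes with no analytic diffeomorphism other than its iterates. The same holds for generic volume-preserving and generic symplectic analytic diffeomorphisms.

**Contents**

1. Introduction
2. The strategy: persistence and growth
3. Persistent symmetries: reduction to a separation result
4. Separation by blow-up
5. Growth of the derivative

## 1. Introduction

### 1.1. The centralizer problem in the analytic category

The symmetries of an analytic map can be hard to destroy. By Koenigs' theorem, a holomorphic germ $z\mapsto cz+\cdots$ with $0<|c|<1$ is conjugate to its linear part. It therefore commutes with a copy of $\mathbb C^*$, and so does every nearby germ. Something of this survives on compact manifolds. For small $\varepsilon$, the circle map $x\mapsto x+\alpha+\varepsilon\sin 2\pi x$ is analytically conjugate to a rotation for a set of $\alpha$ of positive measure [Ar]. We show that, in the sense of Baire, such symmetries are exceptional on every closed manifold.

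Let $M$ be a closed connected real-analytic manifold of dimension $d\ge1$, and let $\mathcal D$ be one of the following groups:

- **(G)** the group $\mathrm{Diff}^\omega(M)$ of all analytic diffeomorphisms;
- **(V)** its subgroup preserving a given analytic volume form $\Omega$, with $d\geq2$;
- **(S)** its subgroup preserving a given analytic symplectic form $\varpi$.

The group $\mathcal D$ is the union of Baire spaces $\mathcal D_a$. These consist of maps that extend to a complex neighborhood of $M$ of width $a$, with uniform convergence on that neighborhood (see Section 2.1).

**Main Theorem.** *In each of the three cases, every $\mathcal D_a$ contains a residual subset $\mathcal R$ with the following property: if $f\in\mathcal R$ and $g\in\mathrm{Diff}^\omega(M)$ commute, then $g$ is an iterate of $f$. In particular, such diffeomorphisms $f$ are dense in $\mathcal D$ for the analytic topology.*

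In cases (V) and (S), the map $g$ is not assumed to preserve the form.

A diffeomorphism has *trivial centralizer* in a group if it commutes there only with its iterates $f^n$, $n\in\mathbb Z$. The theorem answers the first two parts of the following question in the analytic category.

**Question 1** (Smale [Sm1, Sm2]). *Are the diffeomorphisms with trivial centralizer dense? Are they residual? Do they contain an open dense set?*

Kopell [Ko] gave a positive answer on the circle, in class $C^r$ with $r\ge2$. In class $C^1$, Bonatti, Crovisier and Wilkinson proved that trivial centralizer is residual on every closed connected manifold [BCW2], after treating the conservative case in [BCW1]. With Vago they showed that it is not open and dense [BCVW].

In higher regularity and dimension at least two, the published results that we know carry dynamical hypotheses, usually some form of hyperbolicity [PY1, PY2, Bu, Fi, RV]. The closest to ours is due to Rocha [Ro], who proved that trivial centralizer is residual among analytic Axiom A diffeomorphisms with strong transversality. For endomorphisms of complex projective space, see Zhang [Zh].

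The Main Theorem has no dynamical hypothesis. Its proof uses no closing lemma and does not require periodic points to exist.

### 1.2. Consequences, and what remains open

**Corollary 1.1.** *The generic $f\in\mathcal D_a$ has no analytic root of order at least two and preserves no nonzero analytic vector field. In case (S) it has no nonconstant analytic first integral.*

Indeed, a root would be an iterate of $f$, so $f$ would have finite order, which Theorem B below excludes. An invariant vector field, such as the Hamiltonian field of a first integral, would make the centralizer uncountable.

The circle maps above show that "residual" cannot be replaced by "almost every parameter in typical families". The theorem concerns analytic symmetries only. It does not settle Smale's question in class $C^\infty$, and it leaves the following open.

**Question 2.** *Is trivial centralizer an open and dense property in $\mathcal D_a$? Does the generic $f\in\mathcal D_a$ have trivial centralizer in $\mathrm{Diff}^\infty(M)$?*

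### 1.3. A special property of analytic maps

The proof in [BCW2] rests on perturbations supported in small balls, which have no analytic counterpart. We use a different property. *A function that is bounded on a fixed complex neighborhood, and whose size on $M$ is at least $e^{-\lambda}$, oscillates at frequencies $O(\lambda)$ only.*

Suppose that a symmetry $g$ of $f$ survives every small perturbation. Perturb $f$ by a wave of frequency $\lambda$ and exponentially small amplitude. By the property above, $g$ can respond only at frequencies below $\Theta\lambda$, for some constant $\Theta$. On the other hand, the commutation relation transports the response along the orbit of the wave, forward or backward in time. If the dynamics carries the frequency above $\Theta\lambda$ in both directions, no response is possible.

There is one difficulty. The symmetry need not depend differentiably on $f$, so its variation could be much larger than the wave and hide it completely. We deal with this by counting. There are about $\lambda^d$ independent waves at our disposal. A variation of $g$ that is much larger than the wave is almost invariant, so it can be detected on the base of a tall tower, using far fewer than $\lambda^d$ sample points. The pigeonhole principle then gives two perturbations whose symmetries nearly agree at all the sample points, and we compare these two.

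In class $C^\infty$ the constant $\Theta$ would be replaced by a power of $\lambda$, and the argument stops there.

### 1.4. Persistence and growth: the structure of the proof

The proof has three parts.

- For generic $f$, every symmetry persists under perturbation. This is the compactness and semicontinuity argument of [BCW2, Section 2], with Montel's theorem in place of Arzelà–Ascoli.
- If the derivatives $Df^n$ are unbounded, only the iterates of $f$ persist. This is Theorem A.
- For generic $f$, the derivatives $Df^n$ are unbounded. This is Theorem B.

Several tools are borrowed. Comparing two function spaces by counting separated sets is the entropy method of Kolmogorov and Vitushkin [KT]. Towers meeting all orbits appear in [BC, BCW2], and our short construction is the marker argument of Borel dynamics [KM]. Lemma 5.3 is a Lipschitz variant of Newman's theorem [Ne]. The last step of Section 5 uses the principle of Gottschalk and Hedlund [GH] that bounded cocycles are coboundaries.

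## 2. The strategy: persistence and growth

In this section we define the spaces $\mathcal D_a$ and reduce the Main Theorem to Theorems A and B.

### 2.1. Background on the analytic topology

By Morrey's theorem [Mo], we may assume that $M$ is an analytic submanifold of some $\mathbb R^q$. Give it the induced metric, with normalized volume $m$. We write $\|\cdot\|$ for the supremum norm on $M$.

Let $\pi$ be the nearest-point retraction onto $M$, which is analytic near $M$, and put
$$\mathcal N_a=\{z\in\mathbb C^q:\operatorname{dist}(z,M)<a\}.$$
Fix $\tau>0$ so small that $\pi$ extends to a bounded holomorphic map on $\mathcal N_\tau$. One more smallness condition on $\tau$, depending only on $M$ and the form, is imposed in Section 2.2.

For $0<a\le\tau$ and an analytic map $u$ from $M$ to a Euclidean space, let $\hat u$ be the holomorphic extension of $u\circ\pi$ to $\mathcal N_a$. Put $\|u\|_a=\sup_{\mathcal N_a}|\hat u|$, with the value $\infty$ if there is no such extension.

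Let $\mathcal D_a$ be the set of $f\in\mathcal D$ such that $\hat f$ exists on $\mathcal N_a$ and has relatively compact image in $\mathcal N_\tau$. Give it the distance $\|f-f'\|_a$. Every $f\in\mathcal D$ belongs to $\mathcal D_a$ for all small $a$, and convergence in $\mathcal D_a$ implies $C^1$ convergence on $M$.

The analytic self-maps of $M$ with $\|f\|_a<\infty$, preserving the form if there is one, make up a complete metric space. The set $\mathcal D_a$ is open in this space, so it is a Baire space.

### 2.2. The available perturbations

Denote by $\phi_X^t$ the flow of a vector field $X$. Call $X$ *admissible* if its flow preserves the given form. In case (G) every field is admissible.

We fix a finite family $\mathcal J$ of analytic bundle maps $J:T^*M\to TM$.

- In case (G), $J$ is the identification given by the metric.
- In case (V), $J$ is defined by $\iota_{J\xi}\Omega=\xi\wedge\beta$, where $\beta$ runs over the restrictions to $M$ of the forms $dx_{i_1}\wedge\dots\wedge dx_{i_{d-2}}$.
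- In case (S), $J$ is defined by $\iota_{J\xi}\varpi=\xi$. Then again $\iota_{J\xi}\Omega=\xi\wedge\beta$, with $\Omega=\varpi^{d/2}$ and $\beta=\frac d2\varpi^{d/2-1}$.

In each case $J\,dH$ is admissible for every smooth function $H$, and every nonzero covector $\xi$ satisfies $J\xi\ne0$ for some $J\in\mathcal J$. A vector $\zeta\in\mathbb R^q$ defines a covector on each tangent space, so we also view $J$ as a $q\times q$ matrix function on $M$.

A *flux field* is a field $X$ for which $\iota_X\Omega$ in case (V), or $\iota_X\varpi$ in case (S), is harmonic. Flux fields are admissible and analytic, and they form a finite-dimensional space. We take $\tau$ so small that all $J\in\mathcal J$ and all flux fields have finite norm $\|\cdot\|_\tau$.

An admissible analytic field $X$ is *available* if $\|X\|_\tau<\infty$. Let $f\in\mathcal D_a$, and suppose that $\|X\|_\tau$ is less than the distance from $\hat f(\mathcal N_a)$ to $\partial\mathcal N_\tau$. Composing $\hat f$ with the time-one map of $\hat X$ gives
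$$\phi_X^1\circ f\in\mathcal D_a,\qquad \|\phi^1_X\circ f-f\|_a\le\|X\|_\tau.\tag{1}$$

By polynomial approximation, every field $J\,dH$ with $H$ smooth is a uniform limit of available fields. In case (G), so is every continuous vector field.

### 2.3. Persistent symmetries

For an integer $L\ge1/\tau$, let $\mathcal K_L$ be the set of analytic maps $g:M\to M$ with $\|g\|_{1/L}\le L$. By Montel's theorem it is compact for uniform convergence on $M$, and in $\mathcal K_L$ uniform convergence implies $C^1$ convergence. Put
$$Z_L(f)=\{g\in\mathcal K_L: fg=gf\}.$$

An analytic diffeomorphism $g$ commuting with $f\in\mathcal D_a$ is a *persistent symmetry* of $f$ if there is $L$ such that the uniform distance from $g$ to $Z_L(f')$ tends to $0$ as $f'\to f$ in $\mathcal D_a$.

**Lemma 2.1.** *For $f$ in a residual subset of $\mathcal D_a$, every analytic diffeomorphism commuting with $f$ is a persistent symmetry.*

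**Proof.** In each $\mathcal K_L$ choose a countable family of closed sets containing a neighborhood basis of every point. For a member $\mathcal B$ of this family, the set
$$\mathcal F(\mathcal B)=\{f\in\mathcal D_a:Z_L(f)\cap\mathcal B\neq\emptyset\}$$
is closed, because $\mathcal B$ is compact. Its boundary is therefore nowhere dense.

Let $f$ avoid these countably many boundaries, and let $g$ commute with $f$. Then $g\in\mathcal K_L$ for some $L$. For every neighborhood $\mathcal B$ of $g$ in the family, $f$ belongs to $\mathcal F(\mathcal B)$, hence to its interior. $\square$

### 2.4. The two main results

We say that $f$ has *unbounded growth* if $\sup_{n\in\mathbb Z}\|Df^n\|=\infty$.

**Theorem A** (Persistent symmetries). *If $f\in\mathcal D_a$ has unbounded growth, then every persistent symmetry of $f$ is an iterate of $f$.*

**Theorem B** (Growth). *The diffeomorphisms with unbounded growth form a residual subset of $\mathcal D_a$.*

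**Proof of the Main Theorem.** Let $\mathcal R$ be the intersection of the residual sets of Lemma 2.1 and Theorem B, and apply Theorem A. $\square$

## 3. Persistent symmetries: reduction to a separation result

In this section and the next, $f\in\mathcal D_a$ has unbounded growth and $g$ is a persistent symmetry, with associated integer $L$. We assume that $g$ is not an iterate of $f$ and derive a contradiction.

An analytic map on $M$ that is not identically zero vanishes only on a null set. Since $f$ has infinite order, almost every $x\in M$ satisfies
$$f^n(x)\ne x\quad(n\neq0),\qquad f^ng(x)\ne x\quad(n\in\mathbb Z).\tag{2}$$

### 3.1. Growing covectors and thin towers

For $\xi\in T_x^*M$, write $\xi_n=\xi\circ Df^n(x)^{-1}$.

**Lemma 3.1.** *For every $\Theta\ge1$ there are a point $x$ satisfying (2), a covector $\xi\in T^*_xM$ and integers $n_+,n_-\ge1$ such that*
$$|\xi|<1,\qquad |\xi_{n_+}|>\Theta,\qquad|\xi_{-n_-}|>\Theta .$$

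**Proof.** The map $F:\xi\mapsto\xi_1$ preserves the Liouville volume on $T^*M$. Consider the compact sets
$$S_\pm=\{\xi:|\xi_{\pm n}|\le\Theta\text{ for all }n\ge0\}.$$
The sets $F^n(S_+)$ decrease to $S_+\cap S_-$, and all have the same finite volume. Hence $S_+$ coincides with $S_+\cap S_-$ up to a null set. The same holds for $S_-$.

By unbounded growth, the open set $\{|\xi|<1\}\setminus(S_+\cap S_-)$ is nonempty. So the open set $\{|\xi|<1\}\setminus(S_+\cup S_-)$ is nonempty too. Its projection to $M$ is open, and thus contains a point satisfying (2). $\square$

**Lemma 3.2.** *For every $\varepsilon>0$ there are a compact set $Q$ with $m(Q)<\varepsilon$ and an integer $N$ such that $M=Q\cup f(Q)\cup\dots\cup f^N(Q)$.*

**Proof.** Let $M'$ be the set of nonperiodic points, which has full measure. Take a Borel injection $u:M'\to[0,1]$, and put
$$E_s=\{x\in M':u(x)\le\inf_{n\in\mathbb Z}u(f^nx)+s\}.$$
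The set $E_0$ meets each orbit at most once. Its iterates are therefore disjoint, and $m(f^k(E_0))<\varepsilon/2$ for some $k$. For small $s>0$ we also have $m(E_s\setminus E_0)<\varepsilon/2$.

The union of $f^k(E_0)$, $E_s\setminus E_0$ and $M\setminus M'$ meets every orbit, and it lies in an open set $U$ with $m(U)<\varepsilon$. The iterates of $U$ cover $M$. By compactness, finitely many iterates of some compact set $Q\subset U$ cover $M$. Applying a power of $f$ makes all the exponents nonnegative. $\square$

### 3.2. Choice of the constants and of the perturbations

The order of the following choices matters. The parameter $\lambda$ is a large integer, and the positive constants $c,C$ do not depend on it. The *spectrum* of a bounded function on a vector space is the support of its Fourier transform, normalized so that $e^{i\langle\zeta,\cdot\rangle}$ has spectrum $\{\zeta\}$.

**The constants $A$ and $\Theta$.** Put $A=1+2\sup_{\mathcal N_\tau}|\pi|$. The geodesic equation of $M$ is analytic. So there is $b\in(0,1]$ such that every unit-speed geodesic extends holomorphically to the strip $|\operatorname{Im}s|\le b$, with values in $\mathcal N_{1/L}$. Put
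$$\Theta=(A+2)/b .$$

**The ball $B$ and the frequencies $\Gamma$.** Take $x,\xi,n_\pm$ from Lemma 3.1, and view $\xi$ as a vector of $\mathbb R^q$. Choose $J\in\mathcal J$ with $J(x)\xi\ne0$. For $0<\eta<1$, let $\Gamma\subset\mathbb R^q$ be the union of the closed balls of radius $\eta$ about $\xi$ and $-\xi$.

By continuity, we can choose $\eta$ and a closed ball $B\subset M$ about $x$ such that, for all $y\in B$:

- **(B1)** $J(y)\xi\ne0$;
- **(B2)** for $-n_-\le n\le n_+$ we have $f^ng(y)\notin B$, and also $f^n(y)\notin B$ unless $n=0$;
- **(B3)** $|\zeta|_{T_yM}\circ Df^n(y)^{-1}|>\Theta$ for all $\zeta\in\Gamma$ and $n\in\{n_+,-n_-\}$.

**The waves.** Let $\varphi_0$ be a real Schwartz function on $\mathbb R^q$ with $\varphi_0(0)=1$ and spectrum in the ball of radius $\eta$. Let $\Phi$ be the gradient of $\varphi_0(z)\sin\langle\xi,z\rangle$. Then $\Phi$ is a Schwartz map with spectrum in $\Gamma$, and $\Phi(0)=\xi$. It is entire, with $|\Phi(z)|\le Ce^{2|\operatorname{Im}z|}$.

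Let $P_\lambda$ be a maximal $\Lambda/\lambda$-separated subset of $B$, where $\Lambda$ is a large constant. For $t=(t_p)\in\mathbb R^{P_\lambda}$, put $|t|=\max|t_p|$ and
$$X_t(y)=J(y)\sum_{p\in P_\lambda}t_p\,\Phi(\lambda(y-p)).$$
This field has the form $J\,dH$ and depends linearly on $t$.

Since $\Phi$ decays rapidly, the sums $\sum_{p'\ne p}|\Phi(\lambda(p-p'))|$ are uniformly small when $\Lambda$ is large. Evaluate $X_t$ at a point $p$ with $|t_p|=|t|$ and use (B1). We see that $\Lambda$ can be fixed so that the first of the following estimates holds; the others follow from the bounds on $\Phi$:
$$c|t|\le\|X_t\|\le C|t|,\qquad \operatorname{Lip}X_t\le C\lambda|t|,\qquad \|X_t\|_\tau\le C\lambda^de^{(A-1)\lambda}|t|.\tag{3}$$
Moreover, as $\lambda\to\infty$,
$$X_t=o(|t|)\ \text{ uniformly in }t\text{ and on each compact set disjoint from }B.\tag{4}$$
There is $c_1>0$ with $\#P_\lambda\ge c_1\lambda^d$.

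**The sample points.** Take $Q$ and $N$ from Lemma 3.2, and choose $\delta>0$ such that the $2\delta$-neighborhood of $Q$ has volume less than $\varepsilon$. Let $\Sigma_\lambda$ be a maximal $1/(2\Theta\lambda)$-separated subset of the $\delta$-neighborhood of $Q$.

For large $\lambda$ we have $\#\Sigma_\lambda\le C_2\varepsilon\lambda^d$, where $C_2$ depends only on $M$ and $\Theta$. We fix $\varepsilon$ so small that, for large $\lambda$,
$$(q+1)(A+2)\,\#\Sigma_\lambda<\#P_\lambda.\tag{5}$$

**The perturbations and their symmetries.** Let
$$T_\lambda=\big(e^{-(A+1)\lambda}\,\mathbb Z\cap[0,e^{-A\lambda}]\big)^{P_\lambda},\qquad f_t=\phi^1_{X_t}\circ f\quad(t\in T_\lambda).$$
By (1) and (3), $\max_{T_\lambda}\|f_t-f\|_a\to0$. Since $g$ is persistent, we can choose $g_t\in Z_L(f_t)$ such that $\max_{T_\lambda}\|g_t-g\|\to0$. The convergence of $f_t$ and $g_t$ also holds in the $C^1$ topology, uniformly in $t\in T_\lambda$.

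### 3.3. The separation result implies Theorem A

The next proposition says that the sample points distinguish the symmetries $g_t$ from one another. It is proved in Section 4.

**Proposition 3.3.** *For large $\lambda$ and all distinct $t,t'\in T_\lambda$,*
$$\max_{\Sigma_\lambda}|g_t-g_{t'}|>e^{-(A+2)\lambda}.$$

**Proof of Theorem A from Proposition 3.3.** For large $\lambda$, partition $M$ into at most $e^{(q+1)(A+2)\lambda}$ pieces of diameter at most $e^{-(A+2)\lambda}$. To $t\in T_\lambda$ associate the list of pieces containing the points $g_t(w)$, $w\in\Sigma_\lambda$. By the proposition, distinct parameters give distinct lists. Therefore
$$e^{\lambda\,\#P_\lambda}\le\#T_\lambda\le e^{(q+1)(A+2)\lambda\,\#\Sigma_\lambda},$$
which contradicts (5). $\square$

## 4. Separation by blow-up

Suppose that Proposition 3.3 fails. Then, along a sequence $\lambda\to\infty$, there are distinct $t,t'\in T_\lambda$ with $|g_t-g_{t'}|\le e^{-(A+2)\lambda}$ on $\Sigma_\lambda$. Put
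$$\sigma=\max\{\|g_t-g_{t'}\|,\ |t-t'|\},\qquad V=\frac{g_t-g_{t'}}\sigma,\qquad W=\frac{X_{t-t'}}\sigma,$$
where differences are taken in $\mathbb R^q$. All these objects depend on $\lambda$. We have $\sigma\to0$ and $\sigma\ge e^{-(A+1)\lambda}$. Hence
$$\|V\|\le1,\qquad |V|\le e^{-\lambda}\ \text{ on }\Sigma_\lambda.\tag{6}$$

We will show that $\|W\|\to0$ and $\|V\|\to0$. By the first estimate in (3), this contradicts the definition of $\sigma$.

We use two classical facts about an entire function $h$ satisfying $|h(s)|\le Ce^{\Theta|\operatorname{Im}s|}$.

- *Paley–Wiener–Schwartz* [Hö, Theorem 7.3.1]: the spectrum of $h|_{\mathbb R}$ lies in $[-\Theta,\Theta]$.
- *Bernstein's inequality* [Bo, Chapter 11]: $\sup_{\mathbb R}|h'|\le\Theta\sup_{\mathbb R}|h|$.

Both extend to vector-valued functions by composing with linear forms.

### 4.1. Blow-ups have bounded spectrum

Let $\gamma$ be a unit-speed geodesic. The function $V\circ\gamma$ is bounded by $1$ on $\mathbb R$. It extends to the strip $|\operatorname{Im}s|\le b$, where it is bounded by $2L/\sigma\le e^{(A+2)\lambda}$. The three lines theorem gives
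$$|V\circ\gamma(s)|\le e^{\Theta\lambda|\operatorname{Im}s|}\qquad(|\operatorname{Im}s|\le b).\tag{7}$$
By Cauchy's estimate on discs of radius $1/\lambda$, we get $\operatorname{Lip}V\le C\lambda$. By (3), we also have $\|W\|\le C$ and $\operatorname{Lip}W\le C\lambda$.

Let $y_\lambda\to y$ in $M$. A map $\tilde V:T_yM\to\mathbb R^q$ is a *blow-up of $V$ at $(y_\lambda)$* if
$$V(w_\lambda)\to\tilde V(v)\quad\text{whenever }w_\lambda\in M\text{ and }\lambda(w_\lambda-y_\lambda)\to v .$$
Blow-ups of $W$ are defined in the same way. By the Arzelà–Ascoli theorem, both exist after passing to a subsequence.

**Lemma 4.1.** *Every blow-up $\tilde V$ has spectrum in the closed ball of radius $\Theta$ in $T^*_yM$, and $\operatorname{Lip}\tilde V\le\Theta\sup|\tilde V|$.*

**Proof.** Fix $v,e\in T_yM$ with $|e|=1$. Choose unit-speed geodesics $\gamma_\lambda$ with $\lambda(\gamma_\lambda(0)-y_\lambda)\to v$ and $\gamma_\lambda'(0)\to e$. Then, for real $s$,
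$$\tilde V(v+se)=\lim V\circ\gamma_\lambda(s/\lambda).$$
By (7) and Montel's theorem, this function of $s$ extends to an entire function bounded by $e^{\Theta|\operatorname{Im}s|}$. Bernstein's inequality gives the Lipschitz bound.

Let $\chi$ be a Schwartz function on $\mathbb R$ whose spectrum is compact and disjoint from $[-\Theta,\Theta]$. By Paley–Wiener–Schwartz, $\int\chi(s)\tilde V(v-se)\,ds=0$ for all $v$. Thus the spectrum of $\tilde V$ lies in $\{\zeta:|\zeta(e)|\le\Theta\}$, and $e$ is arbitrary. $\square$

**Lemma 4.2.** *Every blow-up $\tilde W$ takes values in $T_yM$ and has spectrum in $\Gamma_y=\{\zeta|_{T_yM}:\zeta\in\Gamma\}$.*

**Proof.** It is the bounded, locally uniform limit of the maps
$$v\longmapsto J(y)\sum_p\frac{t_p-t'_p}\sigma\,\Phi\big(v+\lambda(y_\lambda-p)\big),\qquad v\in T_yM,$$
each of which has both properties. $\square$

### 4.2. The linearized commutation relation

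We extend $Df$ and $Dg$ by zero on the normal spaces of $M$.

**Lemma 4.3.** *Uniformly in $w\in M$,*
$$V(fw)=Df(gw)\,V(w)+W(fg_tw)-Dg(fw)\,W(fw)+o(1).\tag{8}$$

**Proof.** By Gronwall's inequality, the trajectories of $X_t$ and $X_{t'}$ from a common point stay within $C|t-t'|$ of each other up to time one. They also stay within $Ce^{-A\lambda}$ of that point. Integrating the difference of their velocities and using (3), we obtain
$$f_t-f_{t'}=X_{t-t'}\circ f+O(\lambda e^{-A\lambda}|t-t'|)=\sigma\,(W\circ f+o(1)).$$

Subtract the relations $f_tg_t=g_tf_t$ and $f_{t'}g_{t'}=g_{t'}f_{t'}$:
$$(f_t-f_{t'})\circ g_t+(f_{t'}g_t-f_{t'}g_{t'})=(g_t-g_{t'})\circ f_t+(g_{t'}f_t-g_{t'}f_{t'}).$$
Evaluate at $w$ and divide by $\sigma$. Up to $o(1)$:

- the first term is $W(fg_tw)$;
- the second is $Df(gw)V(w)$, because $f_{t'}\to f$ in $C^1$;
- the third is $V(fw)$, because $\operatorname{Lip}V\le C\lambda$ and $\|f_t-f\|\le Ce^{-A\lambda}$;
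- the fourth is $Dg(fw)W(fw)$, because $g_{t'}\to g$ in $C^1$. $\square$

### 4.3. The growing covectors force $W\to0$

Suppose that $|W(y_\lambda)|\ge c>0$ along a subsequence, with $y_\lambda\to y$. By (4), $y\in B$. Pass to a further subsequence along which we have a blow-up $\tilde W$ at $(y_\lambda)$, and blow-ups $\tilde V_n$ of $V$ at $(f^ny_\lambda)$ for $-n_-\le n\le n_+$. Then $\tilde W(0)\ne0$.

Put $v_n=\tilde V_n\circ Df^n(y)$, a map defined on $T_yM$. If $\lambda(w_\lambda-y_\lambda)\to v$, then $V(f^nw_\lambda)\to v_n(v)$.

Apply (8) at $w=f^{n-1}w_\lambda$, for $-n_-<n\le n_+$. The point $fg_tw$ tends to $f^ng(y)$, and the point $fw$ tends to $f^n(y)$. By (B2) and (4), the limit relations are
$$v_n=Df(f^{n-1}gy)\,v_{n-1}\quad(n\ne0),\qquad v_0=Df(f^{-1}gy)\,v_{-1}-Dg(y)\,\tilde W .$$
Combining them gives
$$Df^{n_+}(gy)\,Dg(y)\,\tilde W=Df^{n_++n_-}(f^{-n_-}gy)\,v_{-n_-}-v_{n_+}.\tag{9}$$

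All the matrices in (9) are constant. By Lemma 4.2, the left side has spectrum in $\Gamma_y$. By Lemma 4.1, the spectrum of $v_n$ lies in
$$\{\zeta\in T_y^*M:|\zeta\circ Df^n(y)^{-1}|\le\Theta\}.$$
For $n=n_+$ and $n=-n_-$, this set is disjoint from $\Gamma_y$, by (B3). So both sides of (9) vanish.

Since $\tilde W$ takes values in $T_yM$ and $g$ is a diffeomorphism, $\tilde W=0$. This contradiction proves that $\|W\|\to0$.

### 4.4. The sample points force $V\to0$

Relation (8) now gives $|V(fw)|\le C|V(w)|+o(1)$. The sets $Q,\dots,f^N(Q)$ cover $M$, so
$$\|V\|\le C\max_Q|V|+o(1).$$

Suppose that $|V(y_\lambda)|\ge c>0$ along a subsequence, with $y_\lambda\in Q$ and $y_\lambda\to y$. Let $\tilde V\ne0$ be a blow-up at $(y_\lambda)$.

Every point of the $\delta$-neighborhood of $Q$ is within $1/(2\Theta\lambda)$ of $\Sigma_\lambda$. By (6), every point of $T_yM$ is therefore within $1/(2\Theta)$ of a zero of $\tilde V$. Lemma 4.1 gives
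$$\sup|\tilde V|\le\tfrac12\sup|\tilde V|,$$
which is absurd. Thus $\|V\|\to0$. This proves Proposition 3.3, and with it Theorem A. $\square$

## 5. Growth of the derivative

For each $K\geq1$, the set of $f\in\mathcal D_a$ with $\sup_n\|Df^n\|\le K$ is closed. To prove Theorem B, it suffices to show that these sets have empty interior. We therefore assume that there is a nonempty open set $\mathcal U\subset\mathcal D_a$ with
$$\|Df^n\|\le K\qquad(f\in\mathcal U,\ n\in\mathbb Z).$$
We first show that no $f\in\mathcal U$ has a nonconstant invariant Lipschitz function. We then create one by moving a rotation number to a rational value.

### 5.1. Eigenfunctions and invariant measures

Let $f\in\mathcal U$. The uniform closure $G$ of its iterates is a compact abelian group of $K$-Lipschitz homeomorphisms.

An *eigenfunction* is a Lipschitz function $\psi:M\to\mathbb C$ such that $\psi\circ f=z\psi$ for some $z$ of modulus one. If $u$ is Lipschitz and $\chi$ is a character of $G$, then $\int_G\overline{\chi(k)}\,u\circ k\,dk$ is an eigenfunction. By the Peter–Weyl theorem, eigenfunctions span a dense subspace of $C^0(M)$.

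Each $f\in\mathcal U$ preserves a probability measure $\mu_f$, chosen as follows. In cases (V) and (S) it is $\Omega$, normalized. In case (G) it is a limit of Cesàro averages of the measures $f^n_*m$, so its density with respect to $m$ lies between $K^{-d}$ and $K^d$.

From now on $t$ is a real parameter. For an available field $X$, put $f_t=\phi^t_X\circ f$, which belongs to $\mathcal U$ for small $t$. If $\theta$ is a Lipschitz map from $M$ to $\mathbb R$ or $\mathbb R/\mathbb Z$, define the small real quantities
$$\Delta_t=\theta\circ f_t-\theta\circ f,\qquad \rho(t)=\int\Delta_t\,d\mu_{f_t}.$$
By Rademacher's theorem, $\Delta_t/t$ converges boundedly and almost everywhere to $d\theta(X)\circ f$. The densities of the $\mu_{f_t}$ are uniformly bounded, so
$$\rho(t)=t\int d\theta(X)\circ f\;d\mu_{f_t}+o(t).\tag{10}$$

**Lemma 5.1.** *In case (G), if $\theta$ is nonconstant, there is an available $X$ such that $\rho(t)>0$ for all small $t>0$.*

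**Proof.** The integral in (10) is at least
$$K^{-d}\int|\nabla\theta|^2\circ f\,dm-K^d\operatorname{Lip}(\theta)\int|X-\nabla\theta|\circ f\,dm .$$
Choose $X$ close enough to $\nabla\theta$ in $L^1$. $\square$

In cases (V) and (S), each $J\in\mathcal J$ comes with a closed form $\beta$, and so with a bracket defined by
$$\{u,v\}\,\Omega=du\wedge dv\wedge\beta .$$
We have $du(J\,dv)=\{u,v\}$. By Stokes' theorem, $\int w\{u,v\}\,\Omega$ is totally antisymmetric in $u,v,w$. This remains true for Lipschitz functions, by approximation.

**Lemma 5.2.** *In cases (V) and (S), let $u$ be Lipschitz and let $O\subset M$ be open and connected. Suppose that $\{u,\psi\}=0$ almost everywhere on $O$, for every eigenfunction $\psi$ and every bracket. Then $u$ is constant on $O$.*

**Proof.** For $H\in C_c^\infty(O)$ we have $\int\psi\{u,H\}\Omega=-\int H\{u,\psi\}\Omega=0$. Eigenfunctions span a dense subspace, so $\{u,H\}=0$ almost everywhere. Varying $H$ and $J$ gives $du=0$ almost everywhere on $O$. $\square$

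### 5.2. Lipschitz semiflows with small orbits

**Lemma 5.3.** *There is $\varepsilon_0>0$, depending only on $M$ and $K$, with the following property. A continuous semiflow $(k_s)_{s\ge0}$ of $K^2$-Lipschitz maps of $M$ that fixes every point of an $\varepsilon_0$-dense set is trivial.*

**Proof.** No point moves by more than $(K^2+1)\varepsilon_0$. Take a uniform limit of the averages $\frac1S\int_0^Sk_s\,ds$, computed in $\mathbb R^q$, along a sequence $S\to\infty$. If $\varepsilon_0$ is small, we can compose this limit with $\pi$.

The result is a Lipschitz map $h:M\to M$ with $h\circ k_s=h$. It is homotopic to the identity, hence onto. It equals the identity on the closed set $F$ of points fixed by all the $k_s$.

A point $y\notin F$ is not isolated in its $h$-fiber, since this fiber contains the orbit of $y$. So $Dh(y)$ is singular wherever it exists. By the area formula, $h(M\setminus F)$ is a null set. It contains the open set $M\setminus F$, which must therefore be empty. $\square$

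### 5.3. There are no invariant functions

**Proposition 5.4.** *If $f\in\mathcal U$, every $f$-invariant Lipschitz function is constant.*

**Proof.** Suppose that $u$ is real, Lipschitz, invariant and nonconstant.

In case (G), take $\theta=u$. Then $\rho(t)=\int(u\circ f_t-u)\,d\mu_{f_t}=0$ for every $X$, which contradicts Lemma 5.1.

Now consider cases (V) and (S). Only countably many level sets of $u$ have interior. Choose a point whose level set has none, and an open ball $O$ about it. If $O$ is small, the open set
$$E=\{y:u(y)\notin u(\overline O)\}$$
is $\varepsilon_0$-dense. Note that $u$ is not constant on $O$.

Fix $J\in\mathcal J$ and $H\in C_c^\infty(O)$, and put $X=J\,dH$. Choose available fields $X_j\to X$ uniformly. Then choose $t_j\downarrow0$ such that $f_j=\phi_j\circ f$ belongs to $\mathcal U$, where $\phi_j=\phi^{t_j}_{X_j}$.

*The averaged semiflow.* The maps $k_{j,n}=f^{-n}f_j^n$ are $K^2$-Lipschitz, and
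$$d(k_{j,n+1}y,\,k_{j,n}y)\le K\,d(\phi_jw,w),\qquad w=f^{n+1}k_{j,n}y.\tag{11}$$
The right side is $O(t_j)$. Along a subsequence, $k_{j,\lfloor s/t_j\rfloor}(y)$ therefore converges, locally uniformly in $(s,y)$, to a continuous family $k_s(y)$.

We have the identity
$$k_{j,n+l}=(f^{-l}k_{j,n}f^l)\circ k_{j,l}.$$
Taking $l=1$ shows that $k_s$ commutes with $f$. Since the $f^{-l}$ are $K$-Lipschitz, the conjugates $f^{-l}k_{j,\lfloor s/t_j\rfloor}f^l$ then converge to $k_s$ uniformly in $l$. The identity now shows that $(k_s)$ is a semiflow.

In (11) we have $u(w)=u(k_{j,n}y)$. As long as $k_{j,n}y$ stays in a given compact subset of $E$, the point $w$ stays away from $\overline O$, and the right side of (11) is $o(t_j)$. Hence $k_s$ fixes every point of $E$. By Lemma 5.3, $k_s=\mathrm{id}$ for all $s$.

*Its effect on eigenfunctions.* Let $\psi,\psi'$ be eigenfunctions with the same eigenvalue, and put
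$$I_{j,n}=\int(\psi\circ k_{j,n})\,\overline{\psi'}\;\Omega .$$
Since $k_{j,n+1}=f^{-1}k_{j,n}f_j$ and $f_j$ preserves $\Omega$, a change of variables gives
$$I_{j,n+1}-I_{j,n}=\int(\psi\circ k_{j,n})\,\big(\overline{\psi'}\circ\phi_j^{-1}-\overline{\psi'}\big)\,\Omega .$$

Sum over $0\le n<1/t_j$ and let $j\to\infty$. In this range $k_{j,n}\to\mathrm{id}$ uniformly, and $(\overline{\psi'}\circ\phi_j^{-1}-\overline{\psi'})/t_j$ tends to $-d\overline{\psi'}(X)$ in $L^1$. We obtain
$$0=\int\psi\,d\overline{\psi'}(X)\,\Omega=\int H\,\{\psi,\overline{\psi'}\}\,\Omega .$$

As $H$ and $J$ were arbitrary, $\{\psi,\overline{\psi'}\}=0$ almost everywhere on $O$, for every bracket. Apply this with $\psi'=\psi$ and with $\psi'=u\psi$. The Leibniz rule gives $\overline\psi\,\{\psi,u\}=0$.

Since $d\psi=0$ almost everywhere on $\{\psi=0\}$, we get $\{\psi,u\}=0$ almost everywhere on $O$. By Lemma 5.2, $u$ is constant on $O$, a contradiction. $\square$

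### 5.4. Moving a rotation number: proof of Theorem B

Fix $f\in\mathcal U$. By Proposition 5.4, every eigenfunction has constant modulus. It is therefore a multiple of $e^{2\pi i\theta}$, where $\theta:M\to\mathbb R/\mathbb Z$ is Lipschitz and
$$\theta\circ f=\theta+\alpha$$
for a constant $\alpha$. Call such a map $\theta$ a *phase*. Since eigenfunctions span a dense subspace, we can fix a nonconstant phase $\theta$.

**Claim.** *There is an available field $X$ such that $\rho(t)\ne0$ for small $t>0$.*

**Proof.** In case (G) this is Lemma 5.1. In the other two cases, by (10), it suffices to find a flux field $X$ for which
$$\int d\theta(X)\,\Omega=\int d\theta\wedge\iota_X\Omega$$
is nonzero.

In case (V), note that $d\theta$ is not exact. Otherwise $\theta$ would have a real lift $\tilde\theta$ with $\tilde\theta\circ f-\tilde\theta$ constant. This constant would vanish because $\tilde\theta$ is bounded, contradicting Proposition 5.4. Poincaré duality and Hodge theory now provide $X$.

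In case (S), suppose that the integral vanishes for all flux fields. For any phase $\theta'$, take $\iota_X\varpi$ to be the harmonic form cohomologous to $d\theta'$. This gives $\int\{\theta,\theta'\}\Omega=0$.

The function $\{\theta,\theta'\}$ is $f$-invariant. Moreover $\mu_f$ is ergodic: the Birkhoff averages of a Lipschitz function are uniformly Lipschitz, so their limits are constant by Proposition 5.4. Hence $\{\theta,\theta'\}=0$ almost everywhere, for every phase $\theta'$. Lemma 5.2, applied to $e^{2\pi i\theta}$ on $M$, shows that $\theta$ is constant, a contradiction. $\square$

Take $X$ as in the claim, and consider the Birkhoff sums
$$S_n=\sum_{i=0}^{n-1}\big(\Delta_t\circ f_t^i-\rho(t)\big).$$
Modulo $1$ and up to a constant, $S_n$ equals $\theta\circ f_t^n-\theta$. So its Lipschitz constant is at most $(K+1)\operatorname{Lip}\theta$. It has zero mean for $\mu_{f_t}$, and is therefore bounded, uniformly in $n$ and in small $t$. This has two consequences.

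First, for a fixed point $y$ of the manifold, $\rho(t)$ is the uniform limit of the continuous functions $t\mapsto\frac1n\sum_{i<n}\Delta_t(f_t^iy)$. So $\rho$ is continuous. Since $\rho(0)=0$, the claim gives a small $t$ such that $\alpha+\rho(t)$ is a rational number $p/l$ that is not an integer.

Second, for this $t$ a subsequence of the averages $\frac1n(S_1+\dots+S_n)$ converges uniformly to a Lipschitz function $w$. The relation $S_{n+1}=S_1+S_n\circ f_t$ gives
$$w-w\circ f_t=\Delta_t-\rho(t).$$

It follows that $\theta_t=\theta+w$ satisfies
$$\theta_t\circ f_t=\theta_t+p/l .$$
The function $e^{2\pi il\theta_t}$ is Lipschitz and $f_t$-invariant, so it is constant by Proposition 5.4. As $M$ is connected, $\theta_t$ is constant, and $p/l$ is an integer. This contradiction proves Theorem B. $\square$
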